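\documentclass[reqno,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}
\def\eps{\varepsilon}
\def\O{\operatorname{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bchi}{\overline{\chi}}

\title{Subconvex bounds for twists on $\GL_3$ via flags modulo $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

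\begin{document}

\begin{abstract}
Let $\pi$ be a fixed cusp form on $\GL_3(\ZZ)$ and $\chi$ a Dirichlet character of prime conductor $q$. We show that
\[
L(\pi\otimes\chi,\tfrac12)\ll q^{3/4-\delta}\qquad\text{for every }\delta<9/80 .
\]
Holowinsky and Nelson obtained $\delta<1/36$, and Sharma $\delta<1/32$. We express the square of the modulus of the $L$-value through the pairing of $\pi$ with a Poincar\'e series whose values are functions on the flag variety over $\Fq$, and we amplify. The off-diagonal part of the norm of this series is a weighted fourth moment of Dirichlet $L$-functions, which we bound by H\"older's inequality, the large sieve and Deligne's theorem. If Dirichlet $L$-functions satisfy the Lindel\"of hypothesis, the same proof gives $\delta<1/8$.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the size of $L(\pi\otimes\chi,\frac12)$ when
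\begin{itemize}
\item $\pi$ is a fixed cusp form on $\GL_3(\ZZ)$, with no assumption of self-duality or temperedness, and
\item $\chi$ is a Dirichlet character whose conductor $q$ is a large prime.
\end{itemize}
One looks for exponents $\delta>0$ such that
\begin{equation}\label{eq:subconvex}
L(\pi\otimes\chi,\tfrac12)\ll_{\pi,\delta}q^{3/4-\delta}.
\end{equation}
The first were found by Munshi \cite{Mu1,Mu2}, who reached $\delta<1/308$. Holowinsky and Nelson \cite{HN} gave a much shorter proof, valid for $\delta<1/36$. The best range that we know of in the literature is $\delta<1/32$, which Sharma \cite{Sh} derived from his bound for twists on $\GL_3\times\GL_2$. More is known for self-dual $\pi$, where the nonnegativity of certain central values is available. In that case Blomer \cite{Bl} proved \eqref{eq:subconvex} for quadratic $\chi$ and $\delta<1/8$; see \cite{GHLN} for other characters.

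We obtain nine tenths of Blomer's saving for all $\pi$ and $\chi$.

\begin{theorem}\label{thm:main}
The estimate \eqref{eq:subconvex} is valid for every $\delta<\delta_0:=9/80$. That is, $L(\pi\otimes\chi,\frac12)\ll_{\pi,\eps}q^{51/80+\eps}$.
\end{theorem}

We have not been able to reach $1/8$ unconditionally. The remaining loss is, however, a matter of $\GL_1$ alone.

\begin{theorem}\label{thm:cond}
Assume the Lindel\"of hypothesis for Dirichlet $L$-functions, jointly in the conductor and the height. Then \eqref{eq:subconvex} is valid for every $\delta<1/8$.
\end{theorem}

The proof uses neither a $\delta$-symbol nor Voronoi summation. Its frame is the amplified relative trace inequality for $\GL_{n+1}\times\GL_n$, with an Eisenstein series on the smaller group, which comes from the work of Marshall \cite{Ma} and Nelson \cite{Ne1,Ne2}; see also Yang \cite{Ya}. Those papers build on the amplification method \cite{DFI} and on the use of test vectors in \cite{MV}. Hu and Nelson \cite{HuN} carried the method over to varying square conductors. They observed that odd conductor exponents would probably call for estimates of character sums.

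We add three things. The first is an explicit family of test vectors for prime conductor, given by values of $\chi$ on the flag variety over $\Fq$ (\S\ref{sec:flags}). The second is a treatment of the off-diagonal terms which does not bound them one at a time. They are indexed by $2\times2$ integer matrices. All matrices of one determinant $D$ can be expanded in the same characters modulo $qD$, with four Dirichlet $L$-functions as coefficient, and we obtain cancellation in the sum over the matrices (\S\ref{sec:O}). The third is a bound for correlations of four of the complete sums that occur in this expansion (Appendix \ref{sec:sums}). Multiplicative characters and the large sieve are used for a related purpose by Dasgupta, Leung and Young \cite{DLY} in the $t$-aspect. Appendix \ref{sec:compare} explains where the exponent comes from.

The bounds of \cite{HN} and \cite{Sh} have been extended to hybrid aspects in \cite{Lin,HX} and to trace functions in \cite{KLMS,LMS}. The former has been extended to number fields in \cite{Berta,Sch}.

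\section{Preliminaries}

\subsection{Asymptotic notation}
The prime $q$ tends to infinity. An object is \emph{fixed} if it is independent of $q$ and $\chi$, and implied constants may depend on fixed objects. As in \cite{HN}, the notation $A\prec B$ stands for $|A|\leq q^{o(1)}B$. It is slightly more convenient to work with $\bchi$, so our aim is
\begin{equation}\label{eq:goal}
L(\pi\otimes\bchi,\tfrac12)\prec q^{3/4-\delta_0}.
\end{equation}

\subsection{General notation}
Put $e(x)=e^{2\pi ix}$, $G=\SL_3(\RR)$ and $\Gamma=\SL_3(\ZZ)$. Euler's function is $\phi$, and multiplicative characters vanish on non-units. The standard column vectors are $\be_j$ and the standard row vectors are $\be_j^*$. We write
\[
\bn_{ij}(x)=1+x\,\be_i\be_j^*,\qquad \ba(y_1,y_2)=\diag(y_1y_2,y_2,1).
\]

We regard $\pi$ as a cuspidal automorphic representation of $\PGL_3(\mathbb A_\QQ)$ that is unramified at every prime. Its coefficients $\lambda(m,n)=\overline{\lambda(n,m)}$ are normalized as in \cite{Go}, with $L(\pi,s)=\sum\lambda(1,n)n^{-s}$, and are set to zero at non-integers. We need two of the Hecke relations, in which $\ell$ is prime:
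\begin{gather}
\lambda(m,1)\lambda(1,n)=\sum_{k\mid(m,n)}\lambda(m/k,n/k),\label{eq:hecke1}\\
\lambda(\ell,1)\lambda(m,n)=\lambda(m\ell,n)+\lambda(m/\ell,n\ell)+\lambda(m,n/\ell).\label{eq:hecke2}
\end{gather}

\subsection{Whittaker functions}\label{sec:whittaker}
Whittaker models are formed with the standard character of $\mathbb A_\QQ/\QQ$. Let $W_p^\circ$ be the spherical vector at $p$ with $W_p^\circ(1)=1$. It vanishes at $\ba(y_1,y_2)$ unless $y_1,y_2\in\ZZ_p$. For nonzero integers $m,n$ one has $\prod_pW_p^\circ(\ba(n,m))=\lambda(|m|,|n|)/|mn|$. If $\varphi\in\pi$ is smooth, with Whittaker function $W_\varphi$, then Fourier expansion and cuspidality give
\begin{equation}\label{eq:constant-term}
\int_{\mathbb A_\QQ/\QQ}\varphi(\bn_{13}(x)g)\,dx=\sum_{y_1,y_2\in\QQ^\times}W_\varphi(\ba(y_1,y_2)g).
\end{equation}

The representation $\pi_q$ is unramified and generic, hence a full unramified principal series. By Bernstein's theorem \cite{Be}, the integral
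\begin{equation}\label{eq:kirillov}
\sum_{i,j\in\ZZ}q^{i}\int_{\GL_2(\ZZ_q)}\bigl|W\bigl(\ba(q^i,q^j)\diag(k,1)\bigr)\bigr|^2\,dk
\end{equation}
is the square of a $\GL_3(\QQ_q)$-invariant norm on its Whittaker model. Here $dk$ has mass one, so \eqref{eq:kirillov} is at least $1$ for $W=W_q^\circ$.

At the real place, every function in $C_c^\infty(\RR^\times\times\RR^\times)$ has the form $W(\ba(y_1,y_2))$ for a smooth vector $W$ \cite[Prop.~5]{Ja}. By \cite{DM}, every smooth vector is a finite sum of vectors $\pi_\infty(f)W'$, with $W'$ smooth and $f\in C_c^\infty(G)$ supported in a prescribed neighborhood of $1$.

\subsection{Rankin--Selberg bounds}
We have $\sum_{n\leq X}|\lambda(1,n)|^2\ll X^{1+\eps}$. We also use the prime number theorem for $\pi\times\tilde\pi$ \cite[Lemma 5.1]{LWY}, in which higher prime powers are negligible for $\GL_3$ by \cite[Prop.~2.4]{RS}. For large $L$ it gives
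\begin{equation}\label{eq:pnt}
\sum_{\substack{L\leq\ell\leq1.1L\\ \ell\text{ prime}}}|\lambda(1,\ell)|^2\asymp\frac{L}{\log L}.
\end{equation}

\subsection{The large sieve}
Let $k\in\{1,q\}$, $1\leq F<q$ and $T\geq1$. Distinct fractions with denominators $kf$, $f\leq F$, are at least $1/kF^2$ apart. The hybrid large sieve (\cite{Ga}; cf.\ \cite[Thm.~9.12]{IK}) therefore reads
\[
\sum_{f\leq F}\ \sideset{}{^*}\sum_{\psi\,(kf)}\int_{-T}^T\Bigl|\sum_{n\leq X}a_n\psi(n)n^{i\theta}\Bigr|^2d\theta\ll(kF^2T+X)\sum_{n\leq X}|a_n|^2,
\]
where the star restricts to primitive characters. Set $\sigma:=\frac12+1/\log q$. The approximate functional equation reduces an $L$-function of conductor at most $qF$ and height at most $T$ to Dirichlet polynomials of length $(qFT)^{1/2+\eps}$. Applying the large sieve to their cubes, with $k=q$, gives
\begin{equation}\label{eq:sixth}
\sum_{f\leq F}\ \sideset{}{^*}\sum_{\psi\,(q)}\ \sideset{}{^*}\sum_{\omega\,(f)}\int_{-T}^T|L(\psi\omega,\sigma+i\theta)|^6d\theta\ll(qT)^\eps\bigl(qF^2T+(qFT)^{3/2}\bigr).
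\end{equation}
Applying it to their squares, with $k=1$, gives for each nontrivial $\psi$ modulo $q$
\begin{equation}\label{eq:fourth}
\sum_{f\leq F}\ \sideset{}{^*}\sum_{\omega\,(f)}\int_{-T}^T|L(\psi\omega,\sigma+i\theta)|^4d\theta\ll(qT)^\eps\,qFT .
\end{equation}

\section{Division of the proof}

\subsection{Approximate functional equation}
Fix a nonzero, nonnegative $V\in C_c^\infty(\RR^\times_+)$, with Mellin transform $\tilde V$, and extend it by zero to $\RR$. Put
\begin{align*}
\Sigma(N)&:=\sum_n\lambda(1,n)\bchi(n)V(n/N),\\
\mathcal S(M,N)&:=\sum_{m,n}\lambda(m,n)\chi(m)\bchi(n)V(m/M)V(n/N).
\end{align*}
Apply \cite[Thm.~5.3]{IK} with auxiliary function proportional to $e^{s^2}\tilde V(\frac12+s)\tilde V(\frac12-s)$. For each fixed $B$ this gives
\[
L(\pi\otimes\bchi,\tfrac12)\ll\int_0^\infty\frac{|\Sigma(N)|}{N^{1/2}}\Bigl(1+\frac N{q^{3/2}}\Bigr)^{-B}\frac{dN}N .
\]
By \eqref{eq:hecke1}, the identity behind Bump's double Dirichlet series, we have $|\Sigma(N)|^2=\sum_{q\nmid k}\mathcal S(N/k,N/k)$. So \eqref{eq:goal} follows if we prove, for $N\prec q^{3/2}$, that
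\begin{equation}\label{eq:S-goal}
\mathcal S(N,N)\prec Nq^{3/2}L^{-1/2}
\end{equation}
with $L=q^{4\delta_0}$. We keep $L$ as a parameter, subject to
\begin{equation}\label{eq:L-range}
q^{1/4}\leq L\leq q^{1/2-\eps}\quad\text{for some fixed }\eps>0 .
\end{equation}

M\"obius inversion gives $\mathcal S(M,N)=\sum_{q\nmid k}\mu(k)\overline{\Sigma(M/k)}\Sigma(N/k)$. The Rankin--Selberg bound and the convexity bound then yield, for $M,N\leq q^3$,
\begin{equation}\label{eq:convexity}
\mathcal S(M,N)\prec\bigl(MN\min(M,q^{3/2})\min(N,q^{3/2})\bigr)^{1/2}.
\end{equation}
This implies \eqref{eq:S-goal} when $N\leq q^{3/2}L^{-1/2}$. We may thus assume that
\begin{equation}\label{eq:Y-range}
Y:=N/q\quad\text{satisfies}\quad q/L\leq Y^2\prec q .
\end{equation}

\subsection{Functions on flags}\label{sec:flags}
A \emph{flag} is a pair $(x,\eta)$ of a nonzero column vector and a nonzero row vector in $\Fq^3$, each taken up to scalars, with $\eta x=0$. Let $\mathcal V$ be the space of functions on flags, with $\langle v,v'\rangle=q^{-3}\sum v\overline{v'}$. It has dimension $\asymp q^3$, and $\GL_3(\Fq)$ acts unitarily on it by $\rho(g)v(x,\eta)=v(g^{-1}x,\eta g)$.

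A \emph{triple} $\tau=(u,w,\xi)$ over a field consists of column vectors $u\neq0$ and $w$ and a row vector $\xi$, with $\xi u=0$ and $\xi w\neq0$. We put $g\tau=(gu,gw,\xi g^{-1})$. To a triple over $\Fq$ we attach the vector $E_\tau\in\mathcal V$ given by
\begin{equation}\label{eq:E}
E_\tau(x,\eta):=\chi\bigl(\det(u,w,x)\cdot\eta w\bigr)\,\bchi(\xi x\cdot\eta u).
\end{equation}
It depends on $u$ only up to scalars. We have $\|E_\tau\|\asymp1$ and
\begin{equation}\label{eq:equivariance}
\rho(g)E_\tau=\bchi(\det g)E_{g\tau}.
\end{equation}
With $v$ the row vector $\det(u,w,\cdot)$, there are three linear relations:
\begin{equation}\label{eq:relations}
\sum_{t\in\Fq}E_{(u,w+tu,\xi)}=0,\qquad\sum_{t\in\Fq}E_{(u,w,\xi+tv)}=0,\qquad\sum_{u\in\PP(\ker\xi)}E_{(u,w,\xi)}=0 .
\end{equation}
The first two follow from $\sum_t\chi(t)=0$. For the third, take a flag with $\xi x\cdot\eta w\neq0$. The vector $x-(\xi x/\xi w)w\in\ker\xi$ is killed by $\det(\cdot,w,x)$ but not by $\eta$. So on $\ker\xi$ the first of these forms is zero or independent of the second, and the sum vanishes.

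\subsection{Amplification}
Let $\tau_0=(\be_1,\be_2,\be_2^*)$. The orbit $G\tau_0$ consists of the real triples with $\xi w=1$, and the stabilizer of $\tau_0$ is $\bn_{13}(\RR)$. Let $\Omega\in C_c^\infty(G\tau_0)$ be fixed and supported in a small enough neighborhood of $\tau_0$.

From now on $\ell,\ell_1,\ell_2$ denote primes in $[L,1.1L]$, and $\alpha_\ell:=\lambda(1,\ell)$. By \eqref{eq:pnt},
\begin{equation}\label{eq:alpha}
\sum_\ell|\alpha_\ell|^2\ll L,\qquad\sum_\ell|\alpha_\ell|\ll L,\qquad\alpha_\ell\ll L^{1/2}.
\end{equation}
Let $\mathcal T_\ell$ be the set of triples of primitive integral vectors with $\xi w=\ell$. For $\tau\in\mathcal T_\ell$ we define $E_\tau$ by reduction modulo $q$, and we set
\[
\tilde\tau=(\tilde u,\tilde w,\tilde\xi):=\Bigl(\frac u{Y\ell^{1/3}},\frac w{\ell^{1/3}},\frac\xi{\ell^{2/3}}\Bigr)\in G\tau_0 .
\]
Our Poincar\'e series is the function $\Theta:G\to\mathcal V$ given by
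\[
\Theta:=\sum_\ell\alpha_\ell\Theta_\ell,\qquad\Theta_\ell(g):=\sum_{\tau\in\mathcal T_\ell}\Omega(g^{-1}\tilde\tau)E_\tau .
\]
The sum is locally finite, and $\Theta(\gamma g)=\rho(\gamma)\Theta(g)$ for $\gamma\in\Gamma$.

\subsection{A formula for $\|\Theta\|^2$}
Opening the square gives
\begin{equation}\label{eq:norm}
\|\Theta\|^2=\sum_{\ell_1,\ell_2}\alpha_{\ell_1}\overline{\alpha_{\ell_2}}\int_{\Gamma\backslash G}\sum_{\substack{\tau_1\in\mathcal T_{\ell_1}\\ \tau_2\in\mathcal T_{\ell_2}}}\Omega(g^{-1}\tilde\tau_1)\overline{\Omega(g^{-1}\tilde\tau_2)}\,\langle E_{\tau_1},E_{\tau_2}\rangle\,dg .
\end{equation}
We sort the terms by the invariants
\begin{equation}\label{eq:invariants}
A=\begin{pmatrix}\ell_1&a\\ b&\ell_2\end{pmatrix}:=\begin{pmatrix}\xi_1w_1&\xi_1w_2\\ \xi_2w_1&\xi_2w_2\end{pmatrix},\qquad D:=\det A .
\end{equation}
Since $\Omega$ has small support, $\xi_iw_j$ is close to $\ell_i^{2/3}\ell_j^{1/3}$ in each nonzero term. We therefore consider only matrices with
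\begin{equation}\label{eq:A-range}
a,b\in[0.9L,1.2L],\qquad\text{and so}\quad|D|<L^2<q .
\end{equation}
Write $\|\Theta\|^2=\mathcal D+\mathcal O$, where $\mathcal D$ collects the terms with $D=0$ and $\mathcal O$ the others. We shall also need the invariants
\begin{equation}\label{eq:XZ}
X_1:=\xi_2u_1,\qquad X_2:=\xi_1u_2,\qquad Z_i:=\det(w_1,w_2,u_i).
\end{equation}

\subsection{Main estimates}
Assume \eqref{eq:L-range} and \eqref{eq:Y-range}. The next three sections prove the following.

\begin{proposition}\label{prop:S}
There is a fixed finite set of weights $\Omega$ as above for which
\[
\mathcal S(N,N)\prec q^{5/2}L^{-2}\max_\Omega\|\Theta\|+Nq^{3/2}L^{-1/2}.
\]
\end{proposition}

\begin{proposition}\label{prop:D}
We have $\mathcal D\prec Y^2L^3$.
\end{proposition}

\begin{proposition}\label{prop:O}
We have $\mathcal O\prec Y^2\bigl(L^3+q^{-3/4}L^{14/3}\bigr)$. Under the hypothesis of Theorem \ref{thm:cond}, the second term can be omitted.
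\end{proposition}

\subsection{Optimization}
Take $L=q^{9/20}=q^{4\delta_0}$. The two terms in Proposition \ref{prop:O} are then equal, and $\|\Theta\|\prec YL^{3/2}$. As $N=qY$, Proposition \ref{prop:S} gives \eqref{eq:S-goal}, and Theorem \ref{thm:main} follows. For Theorem \ref{thm:cond} we take $L=q^{1/2-\eps}$ instead.

\section{Estimates for $\mathcal S$}
In this section we prove Proposition \ref{prop:S}.

\subsection{The place $q$}
Normalize the invariant norm on $\pi_q$ so that $W_q^\circ$ is a unit vector. The vectors of $\pi_q$ fixed by the principal congruence subgroup of level $q$ form a representation of $\GL_3(\Fq)$ isomorphic to $\mathcal V$. Choose an equivariant isometry $v\mapsto W_v$ from $\mathcal V$ onto this space. Put $E_0:=E_{\tau_0}$.

\begin{lemma}\label{lem:local}
There is a number $\kappa$ with $|\kappa|\gg q$ such that, for $m,n\in\QQ_q^\times$,
\[
W_{E_0}(\ba(n/q,m/q))=\begin{cases}\kappa\,\chi(m)\bchi(n)&\text{if }m,n\in\ZZ_q^\times,\\0&\text{otherwise.}\end{cases}
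\]
\end{lemma}

\begin{proof}
Put $R_{ij}(v):=W_v(\ba(q^i,q^j))$. This functional transforms under $\bn_{12}(x)$ and $\bn_{23}(x)$, for $x\in\ZZ_q$, by the additive character evaluated at $q^ix$ and $q^jx$. It is invariant under $\bn_{13}(x)$. Hence $R_{ij}=0$ if $\min(i,j)<-1$. If $i\geq0$ or $j\geq0$, then $R_{ij}(E_0)=0$ by the first or second relation in \eqref{eq:relations}. By \eqref{eq:equivariance}, $\rho(\ba(n,m))E_0=\chi(m)\bchi(n)E_0$ for units $m,n$. So the formula holds with $\kappa=R(E_0)$, where $R:=R_{-1,-1}$.

To bound $\kappa$ from below, put $E^u:=E_{(u,\be_3,\be_3^*)}$ for $u\in\PP(\ker\be_3^*)$. The group $\GL_2(\Fq)$ permutes these vectors, up to factors of modulus one. By the first relation in \eqref{eq:relations}, every $R_{ij}$ kills $E^{\be_1}$, and $R_{ij}$ kills all $E^u$ when $j\geq0$. The group $\bn_{12}(\Fq)$ permutes the $E^u$ with $u\neq\be_1$ transitively, and their sum is $-E^{\be_1}$. So $R_{ij}$ also kills all $E^u$ when $i\geq0$, while $|R(E^u)|=|R(E^{\be_2})|$ for $u\neq\be_1$. For the vector $E^{\be_2}$, the integral \eqref{eq:kirillov} thus equals $|R(E^{\be_2})|^2/(q+1)$. It is also at least $\|E^{\be_2}\|^2$. Hence $|R(E^{\be_2})|\gg q^{1/2}$.

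Finally, $R$ transforms under the upper unipotent group over $\Fq$ by a nondegenerate character. It is therefore supported on the open orbit of that group on flags, and so is a constant multiple of
\[
v\mapsto\sum_{r,s,t\in\Fq}v\bigl((t,s,1)^{\mathsf T},(1,-r,rs-t)\bigr)\,e\Bigl(-\frac{r+s}q\Bigr).
\]
At the flag displayed, $E_0=\chi(-r)\bchi(s)$. Also $E^{\be_2}=\chi(-t)\chi(s-t/r)$ if $r\neq0$, and $E^{\be_2}=0$ if $r=0$. Evaluating Gauss sums, we find that the two sums have moduli $q^2$ and $q^{3/2}$. Thus $|\kappa|=q^{1/2}|R(E^{\be_2})|\gg q$.
\end{proof}

\subsection{Unfolding}
By \S\ref{sec:whittaker}, there is a fixed smooth vector $W^*$ of $\pi_\infty$ with
\[
W^*(\ba(y_1,y_2))=y_1y_2V(y_1)V(y_2),
\]
and $W^*$ is a finite sum of vectors $\pi_\infty(f)W'$ with $f$ supported near $1$. For each summand, define $\Omega$ by $\Omega(g^{-1}\tau_0)=\int_\RR f(\bn_{13}(x)g)\,dx$. For $v\in\mathcal V$, let $\varphi_v\in\pi$ have Whittaker function $W'\otimes W_v\otimes\bigotimes_{p\neq q}W_p^\circ$. Then $\varphi_{\rho(\gamma)v}(\gamma g)=\varphi_v(g)$ for $\gamma\in\Gamma$ and $g\in G$, so we may define
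\[
\mathcal P_\ell:=\sum_{(f,W')}\int_{\Gamma\backslash G}\varphi_{\Theta_\ell(g)}(g)\,dg .
\]
The sum of $|\varphi_v|^2$ over an orthonormal basis of $\mathcal V$ is invariant under $\GL_3(\hat\ZZ)$. Its integral over $\Gamma\backslash G$ is a fixed multiple of $\dim\mathcal V$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\sum_\ell\alpha_\ell\mathcal P_\ell\ll q^{3/2}\max_\Omega\|\Theta\| .
\end{equation}

We now compute $\mathcal P_\ell$. Using $\Gamma$, we can move $u$ to $\be_1$ and $w$ into the span of $\be_1,\be_2$. The orbits of $\Gamma$ on $\mathcal T_\ell$ are then seen to be represented by
\[
(\be_1,\ \be_2,\ \ell\be_2^*-qr\be_3^*)\quad\text{and}\quad(\be_1,\ qr\be_1+\ell\be_2,\ \be_2^*),\qquad1\leq r<\ell .
\]
Each has stabilizer $\bn_{13}(\ZZ)$. In the two cases $E_\tau$ equals $\bchi(\ell)E_0$ and $\chi(\ell)^2E_0$. We have $\tilde\tau=h\tau_0$, where $h\in G$ is a scalar multiple of
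\[
\bn_{23}(qr/\ell)\,\ba\bigl(1/Y,1/(Y\ell)\bigr)\quad\text{and}\quad\bn_{12}(qr/\ell)\,\ba\bigl(1/(Y\ell),\ell/Y\bigr)
\]
respectively. The orbit of $\tau$ contributes
\[
\int_{\bn_{13}(\ZZ)\backslash G}\varphi_{E_\tau}(g)\Omega(g^{-1}h\tau_0)\,dg=\frac{h_{33}}{h_{11}}\int_Gf(g)\int_0^1\varphi_{E_\tau}(\bn_{13}(x)hg)\,dx\,dg .
\]
Since $E_0$ is invariant under $\bn_{13}(\Fq)$, the formula \eqref{eq:constant-term} and Lemma \ref{lem:local} give
\[
\int_0^1\varphi_{E_0}(\bn_{13}(x)g)\,dx=\kappa\sum_{m,n\neq0}\frac{\lambda(|m|,|n|)}{|mn|}\chi(m)\bchi(n)W'(\ba(n/q,m/q)g).
\]
We sum over $(f,W')$ and over $r$. The sum over $r$ produces the Ramanujan sum $c_\ell(n)=\ell\,1_{\ell\mid n}-1$, and we get
\begin{multline*}
\frac{q^2}\kappa\mathcal P_\ell=\sum_{m,n\geq1}\lambda(m,n)\chi(m)\bchi(n)\Bigl\{\bchi(\ell)c_\ell(m)V\Bigl(\frac m{N\ell}\Bigr)V\Bigl(\frac nN\Bigr)\\
+\chi(\ell)^2c_\ell(n)V\Bigl(\frac{m\ell}N\Bigr)V\Bigl(\frac n{N\ell}\Bigr)\Bigr\}.
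\end{multline*}

\subsection{Cleaning up}
By \eqref{eq:hecke2}, the last expression equals
\[
\ell\lambda(\ell,1)\mathcal S(N,N)-\ell\bchi(\ell)\mathcal S(N,N/\ell)-\bchi(\ell)\mathcal S(N\ell,N)-\chi(\ell)^2\mathcal S(N/\ell,N\ell).
\]
By \eqref{eq:convexity}, the last three terms are $\prec Nq^{3/2}L^{1/2}$. We multiply by $\alpha_\ell=\overline{\lambda(\ell,1)}$ and sum over $\ell$. Proposition \ref{prop:S} then follows from \eqref{eq:pnt}, \eqref{eq:alpha}, \eqref{eq:CS} and $|\kappa|\gg q$.

\section{Estimates for $\mathcal D$}
Here we prove Proposition \ref{prop:D}. The first two subsections will be used again for $\mathcal O$.

\subsection{Active pairs}\label{sec:active}
Call $\beta=(w,\xi)$ \emph{active} at $g$ if $\Omega(g^{-1}\tilde\tau)\neq0$ for some $\tau=(u,w,\xi)$ in some $\mathcal T_\ell$. Give the plane $\ker\xi$ the area form $[y,y']=\det(w,y,y')/\xi w$. For this form the lattice $\Lambda:=\ZZ^3\cap\ker\xi$ has covolume one.

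The element $g$ is determined by two data: the pair $(g^{-1}\tilde w,\tilde\xi g)$, and the area-preserving map $\ell^{-1/3}g^{-1}$ from $\ker\xi$ to $\ker(\tilde\xi g)$. Haar measure on $G$ is the product of the invariant measure on pairs and the Haar measure of $\SL_2(\RR)$ on such maps. If $\beta$ is active, the first datum lies in a fixed compact set, so $\ker(\tilde\xi g)$ can be identified with $\RR^2$ with bounded distortion. In this way $g$ makes $\Lambda$ a unimodular lattice in $\RR^2$. The vectors $u$ with $\Omega(g^{-1}\tilde\tau)\neq0$ are primitive vectors of $\Lambda$ of length $\asymp Y$.

Fix one such $u$. Any other, say $u'$, has $[u,u']\ll Y^2$, and each value of $[u,u']$ is taken $\O(1)$ times. The two are proportional modulo $q$ only if $q\mid[u,u']$. For a point $z\in\PP(\Lambda/q\Lambda)$, let $c_\beta(z)$ be the sum of $\Omega(g^{-1}\tilde\tau)$ over the primitive $u$ that reduce to $z$. We have shown that
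\begin{equation}\label{eq:c}
c_\beta(z)\prec1,\qquad\sum_z|c_\beta(z)|\ll Y^2 .
\end{equation}
Moreover, the existence of $u$ forces
\begin{equation}\label{eq:minimum}
|y|\gg1/Y\quad\text{for all }0\neq y\in\Lambda .
\end{equation}
The contribution of $(\beta_1,\beta_2)$ to the integrand in \eqref{eq:norm} is
\begin{equation}\label{eq:pair}
\sum_{z_1,z_2}c_{\beta_1}(z_1)\overline{c_{\beta_2}(z_2)}\,k(z_1,z_2),\qquad k(z_1,z_2):=\langle E_{(z_1,w_1,\xi_1)},E_{(z_2,w_2,\xi_2)}\rangle .
\end{equation}

\subsection{Counting}
We say that $(\beta_1,\beta_2)$ has type $0$, $1$ or $2$ according to how many of the equalities $w_1=w_2$ and $\xi_1=\xi_2$ hold.

\begin{lemma}\label{lem:volume}
Given $A$, integrate over $g\in\Gamma\backslash G$ the number of $(\beta_1,\beta_2)$ with matrix $A$ and of a given type such that both $\beta_i$ are active at $g$. The result is $\prec L^2$ for types $0$ and $2$, and $\prec L^3$ for type $1$. If both $\beta_i$ are active and $w_1\neq w_2$, then $w_1,w_2$ are independent modulo $q$. The same holds for $\xi_1,\xi_2$.
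\end{lemma}

\begin{proof}
Unfold the sum over $\xi_1$, so that $\xi_1=\be_3^*$. Write $w_1=w'+\ell_1\be_3$ with $w'\in\Lambda$. The stabilizer of $\xi_1$ is $\SL_2(\ZZ)\ltimes\ZZ^2$, and its translations reduce $w'$ modulo $\ell_1\Lambda$. The pair $\beta_2$ is determined by
\[
y:=\ell_1w_2-aw_1\in\Lambda,\qquad\zeta:=\xi_2|_\Lambda\in\Lambda^*\cong\Lambda .
\]
These satisfy
\[
|y|,|\zeta|\ll L,\qquad\zeta(y)=D,\qquad y\equiv-aw'\quad\text{and}\quad\zeta(w')\equiv b\pmod{\ell_1}.
\]
We have $y=0$ exactly when $w_1=w_2$, and $\zeta=0$ exactly when $\xi_1=\xi_2$. By \eqref{eq:minimum} and $LY=o(q)$, a nonzero $y$ or $\zeta$ stays nonzero modulo $q$. This proves the assertions about independence.

By \S\ref{sec:active}, the integral is bounded by a constant times the mean number of such $(w',y,\zeta)$, the mean being over unimodular lattices and restricted to those satisfying \eqref{eq:minimum}. By Siegel's mean value formula, the mean number of nonzero vectors of length at most $R$ is $\O(R^2)$. We claim that, for $1\leq R_i\leq q$ and any integer $D'$, the mean number of pairs of nonzero vectors with
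\[
|y|\leq R_1,\qquad|\zeta|\leq R_2,\qquad\zeta(y)=D'
\]
is $\prec R_1R_2$. If $D'\neq0$, the integer matrices of determinant $D'$ fall into $\prec|D'|$ orbits under $\SL_2(\ZZ)$. Each contributes $\O(R_1R_2/|D'|)$, because
\begin{equation}\label{eq:haar}
\operatorname{vol}\{h\in\SL_2(\RR):\text{the rows of $h$ have lengths}\leq r_1,r_2\}\ll r_1r_2 .
\end{equation}
If $D'=0$, both vectors are multiples of one primitive $y_0$. The count is then $\ll\sum_{y_0}R_1R_2|y_0|^{-2}$, where $1/Y\ll|y_0|\leq R_1$, and Siegel's formula gives the claim.

Suppose $a\neq\ell_1$. Then $y$ determines $w'$ and is nonzero, and the mean is $\prec L^2$. Suppose $a=\ell_1$. Then $y\in\ell_1\Lambda$. There are at most $\ell_1$ choices of $w'$ if $\zeta\notin\ell_1\Lambda^*$, and at most $\ell_1^2$ otherwise. For type $0$ we get $\prec L\cdot L+1\cdot L^2$. For type $1$ we get $\ll L^2\cdot L+1\cdot L^2$. For type $2$ we get $\ll L^2$.
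\end{proof}

\subsection{The diagonal and its neighbors}
For given $\ell_1,\ell_2$, at most two matrices $A$ have $D=0$. We bound \eqref{eq:pair} by means of \eqref{eq:c} and Lemma \ref{lem:pointwise} of the appendix.

In type $0$ we have $k\ll q^{-3/2}$, except on $\O(1)$ rows, columns and graphs of bijections, where $k\ll q^{-1}$. So \eqref{eq:pair} is $\prec Y^4q^{-3/2}+Y^2q^{-1}\prec Y^2q^{-1/2}$. In type $1$ we have $k\ll q^{-2}$, except on one row and one column, where $k\ll q^{-1}$. So \eqref{eq:pair} is $\prec Y^2q^{-1}$. In type $2$ we have $\ell_1=\ell_2$, and \eqref{eq:pair} is $\prec Y^2$. By Lemma \ref{lem:volume} and \eqref{eq:alpha},
\[
\mathcal D\prec Y^2\bigl(L^4q^{-1/2}+L^5q^{-1}+L^3\bigr)\ll Y^2L^3 .
\]

\section{Estimates for $\mathcal O$}\label{sec:O}
It remains to prove Proposition \ref{prop:O}. Throughout, $D\neq0$, so that $q\nmid D$ and only type $0$ occurs. The linear map
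\begin{equation}\label{eq:coordinates}
x\mapsto\bigl(\xi_1x,\ \xi_2x,\ \det(w_1,w_2,x)\bigr)
\end{equation}
has determinant $D$. In these coordinates
\[
w_1=(\ell_1,b,0),\quad w_2=(a,\ell_2,0),\quad u_1=(0,X_1,Z_1),\quad u_2=(X_2,0,Z_2).
\]
Call $A$ \emph{special} if $(D,\ell_1\ell_2)>1$, and \emph{generic} otherwise. By \eqref{eq:A-range}, a special matrix has $a$ or $b$ in $\{\ell_1,\ell_2\}$, and $(D,\ell_1\ell_2)\ll L$. The entries of $A$ have no common factor, since otherwise they would all be equal. We put
\[
t_A:=b/\ell_1,\qquad t_A':=\ell_2/a,\qquad T:=L^2/|D|\geq1,\qquad U:=YL .
\]
For generic $A$, the fractions $t_A$ and $t'_A$ are reduced, and they define the same unit modulo $D$.

\subsection{Characters modulo $q$}
Identify the point $z_i$ in \eqref{eq:pair} with $Z_i/X_i\in\PP^1(\Fq)$. By \eqref{eq:equivariance}, the kernel $k(z_1,z_2)$ depends only on $A$, and it is unchanged when $z_1$ and $z_2$ are multiplied by a common factor. We may therefore define
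\begin{equation}\label{eq:M}
K_A(s):=q^{3/2}k(1,-s),\qquad M_A(\psi):=q^{-1/2}\sum_{s\in\Fq^\times}K_A(s)\overline\psi(s),
\end{equation}
and write
\begin{equation}\label{eq:k-expansion}
k=k^\circ+\frac1{q(q-1)}\sum_{\psi\neq1}M_A(\psi)\,\psi(-X_1Z_2)\overline\psi(X_2Z_1).
\end{equation}
Here $\psi$ runs over characters modulo $q$, and $k^\circ$ is constant on each product of two of the sets $\{0\}$, $\{\infty\}$, $\Fq^\times$. Lemma \ref{lem:mellin} provides a set $\mathcal E\ni1$ of $\O(1)$ characters, independent of $A$, such that $M_A(\psi)\ll1$ for $\psi\notin\mathcal E$. For all $\psi$ we have $M_A(\psi)\ll q^{1/2}$.

Two parts of $\mathcal O$ can be removed at once. The first comes from $k^\circ$. Its row and column sums vanish, by the third relation in \eqref{eq:relations}. Its four values on $\{0,\infty\}^2$ are $\O(q^{-1})$, by Lemma \ref{lem:pointwise}. So it is $\O(q^{-2})$ when exactly one $z_i$ lies in $\Fq^\times$, and $\O(q^{-3})$ when both do. Its contribution to \eqref{eq:pair} is then $\prec q^{-1}$. By Lemma \ref{lem:volume} and \eqref{eq:Y-range}, its contribution to $\mathcal O$ is $\prec L^6/q\leq Y^2L^3$.

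The second comes from special $A$ and $\psi\notin\mathcal E$. By Parseval and \eqref{eq:c}, these characters contribute $\prec Y^2/q$ to \eqref{eq:pair}. There are $\O(L)$ special matrices for each $(\ell_1,\ell_2)$, so the total is $\prec Y^2L^5/q\leq Y^2L^3$.

For $\psi\neq1$, put
\[
\mathcal I(A,\psi):=\int_{\Gamma\backslash G}\sum_{\tau_1,\tau_2}\Omega(g^{-1}\tilde\tau_1)\overline{\Omega(g^{-1}\tilde\tau_2)}\,\psi(-X_1Z_2)\overline\psi(X_2Z_1)\,dg,
\]
the sum being over pairs with matrix $A$. What is left of $\mathcal O$ is $\mathcal O_1+\mathcal O_2$, where
\begin{align*}
\mathcal O_1&:=\frac1{q(q-1)}\sum_{1\neq\psi\in\mathcal E}\ \sum_{A}\alpha_{\ell_1}\overline{\alpha_{\ell_2}}M_A(\psi)\mathcal I(A,\psi),\\
\mathcal O_2&:=\frac1{q(q-1)}\sum_{\psi\notin\mathcal E}\ \sum_{A\text{ generic}}\alpha_{\ell_1}\overline{\alpha_{\ell_2}}M_A(\psi)\mathcal I(A,\psi).
\end{align*}

\subsection{The archimedean integral}
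By \eqref{eq:coordinates}, $G$ acts simply transitively on the real $(\beta_1,\beta_2)$ with matrix $A$. Hence
\[
\mathcal J_A(\mathbf x):=\int_G\Omega(g^{-1}\tilde\tau_1)\overline{\Omega(g^{-1}\tilde\tau_2)}\,dg
\]
depends only on $A$ and on $\mathbf x=(x_1,x_2,x_3,x_4):=U^{-1}(X_1,Z_1,X_2,Z_2)$. It is smooth and compactly supported on $\RR^4$. Let $\tilde{\mathcal J}_A(\mathbf s)$ be the integral of $\mathcal J_A(\mathbf x)\prod|x_j|^{s_j-1}$ over any one of the sixteen orthants. For $\theta\in\RR^4$, put
\[
\mu_T(\theta):=\bigl((1+|\theta_1+\theta_2|)(1+|\theta_3+\theta_4|)(1+|\theta_1+\theta_3|)(1+|\theta_1|/T)\bigr)^{-30}.
\]

\begin{lemma}\label{lem:arch}
If $s_j=\sigma+i\theta_j$, then $\tilde{\mathcal J}_A(\mathbf s)\prec T^{-1}\mu_T(\theta)$.
\end{lemma}

\begin{proof}
We first prove the bound $\prec T^{-1}$, with absolute values inside all integrals. Let $I_1(g)$ be the integral of $|\Omega(g^{-1}\tilde\tau_1)||x_1x_2|^{\sigma-1}$ over $x_1,x_2$. By Cauchy--Schwarz and symmetry, it is enough to show that $\int I_1(g)^2dg\prec T^{-1}$, the integral being over those $g$ for which both pairs $(g^{-1}\tilde w_i,\tilde\xi_ig)$ are bounded.

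In the notation of the proof of Lemma \ref{lem:volume}, $X_1=\zeta(u_1)$ and $Z_1=[y,u_1]$. So $x_1$ and $x_2$ are the values at $g^{-1}\tilde u_1\in\RR^2$ of two linear forms $r_1,r_2$, with $|r_j|\ll1$ and $|\det(r_1,r_2)|=1/T$. Changing variables and using Cauchy--Schwarz, we find
\[
I_1(g)\ll T^{-1}\int_{|u|\ll1}|r_1(u)r_2(u)|^{\sigma-1}du\prec T^{-1}(|r_1||r_2|)^{\sigma-1}.
\]
By \S\ref{sec:active} and \eqref{eq:haar}, the set of $g$ with $|r_1|\asymp R_1$ and $|r_2|\asymp R_2$ has measure $\O(TR_1R_2)$. The sum of $T^{-1}(R_1R_2)^{2\sigma-1}$ over dyadic $R_j\ll1$ is $\prec T^{-1}$, as required.

Now put $\vartheta_j=x_j\partial/\partial x_j$. The operators $\vartheta_1+\vartheta_2$ and $\vartheta_3+\vartheta_4$ generate the dilations of $u_1$ and $u_2$. They replace one factor $\Omega$ by another fixed weight. Next, translate $g$ by the element that is $\diag(z,z,z^{-2})$ in the coordinates \eqref{eq:coordinates}. This shows that $\mathcal J_A$ is unchanged if we replace each $(X_i,Z_i)$ by $(zX_i,z^{-2}Z_i)$ and each weight $\Omega(u,w,\xi)$ by $\Omega(u,zw,\xi/z)$. So $\vartheta_1+\vartheta_3-2\vartheta_2-2\vartheta_4$ turns $\mathcal J_A$ into a sum of two integrals of the same kind. Finally, the basis dual to $r_1,r_2$ has length $\O(T)$, so $\vartheta_1^n$ costs a factor $\O(T^n)$. Integration by parts with these four operators gives the factor $\mu_T$.
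\end{proof}

\subsection{Characters modulo $D$}
For a character $\omega$ modulo $D$ and $s_j=\sigma+i\theta_j$, set
\[
\mathbf L(\psi\omega,\theta):=\bigl|L(\psi\omega,s_1)L(\overline{\psi\omega},s_2)L(\overline{\psi\omega},s_3)L(\psi\omega,s_4)\bigr|,
\]
where the $L$-functions are those of the underlying primitive characters.

\begin{lemma}\label{lem:spectral}
Let $\psi\neq1$.
\begin{enumerate}[(i)]
\item For every $A$ of determinant $D$,
\[
\mathcal I(A,\psi)\prec Y^2(D,\ell_1\ell_2)^{1/2}\sum_{\omega\,(D)}\int\mathbf L(\psi\omega,\theta)\mu_T(\theta)\,d\theta .
\]
\item Let $A$ run over the generic matrices of determinant $D$. Put $\gamma_A(\theta):=T\tilde{\mathcal J}_A(\mathbf s)/\mu_T(\theta)\prec1$. For any complex numbers $\nu_A$,
\[
\sum_A\nu_A\mathcal I(A,\psi)\prec Y^2\sum_{\text{orthants}}\ \sum_{\omega\,(D)}\int\mathbf L(\psi\omega,\theta)\Bigl|\sum_A\nu_A\gamma_A(\theta)\overline\omega(t_A)\Bigr|\mu_T(\theta)\,d\theta .
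\]
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma$ acts freely on the integral $(\beta_1,\beta_2)$ with matrix $A$. Taking the image of $\ZZ^3$ under \eqref{eq:coordinates} identifies the orbits with the sublattices of $\ZZ^3$ of index $|D|$ that contain $A\ZZ^2\times0$. The group $C=\ZZ^2/A\ZZ^2$ is cyclic of order $|D|$. These sublattices are therefore
\[
\{(x,Z)\in\ZZ^2\times\ZZ:\ \bar x\in mC,\ Z\equiv h(\bar x)\bmod d\},
\]
where $md=|D|$ and $h\in\operatorname{Hom}(mC,\ZZ/d)$. Thus $\mathcal I(A,\psi)$ is the sum of $\mathcal J_A(\mathbf x)\psi(-X_1Z_2)\overline\psi(X_2Z_1)$ over the $(m,h)$ for which the $w_i$ and $\xi_i$ are primitive, and over primitive vectors $u_1,u_2$ of the sublattice. The group $(\ZZ/d)^\times$ acts on $h$ and preserves the primitivity of $w_i$ and $\xi_i$. There are $\prec1$ choices of $m$ and of an orbit of this action, and we treat each separately.

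Put $h_1=h(0,m)$ and $h_2=h(m,0)$. As $\xi_i$ is primitive, $u_i$ lies in the sublattice exactly when $m\mid X_i$ and $Z_i\equiv h_iX_i/m\bmod d$. Let $c_i$ be the order of $h_i$, and write $h_i=(d/c_i)j_i$ with $j_i\in(\ZZ/c_i)^\times$. The orbit consists of the $jh$ with $j\in(\ZZ/c)^\times$, where $c=\operatorname{lcm}(c_1,c_2)$. The columns of $A$ give the relations
\[
\ell_1h_2+bh_1=0,\qquad ah_2+\ell_2h_1=0 .
\]
Hence $c/(c_1,c_2)$ divides $(D,\ell_1\ell_2)$. If $A$ is generic, then $c_1=c_2=c$ and $-j_2/j_1\equiv t_A\bmod c$. In that case $w_i$ and $\xi_i$ are automatically primitive, since their contents divide $\ell_i$ and $D$. So for generic $A$ the orbits are indexed by the pairs $(m,c)$ with $mc\mid D$, independently of $A$.

We remove the primitivity of $u_i$ by a sum over $k_i$ prime to $q$, with weight $\mu(k_i)$. We then extract the greatest common divisor $c_i/f_i$ of $X_i/(k_im)$ and $c_i$. This gives
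\[
(X_i,Z_i)=\frac{k_ic_i}{f_i}\Bigl(mn_i,\ \frac d{c_i}n_i'\Bigr),\qquad f_i\mid c_i,\quad(n_in_i',f_i)=1,\quad n_i'\equiv jj_in_i\bmod f_i .
\]
The number of $j\in(\ZZ/c)^\times$ that satisfy both congruences is
\[
\frac{\phi(c)}{\phi(f_1)\phi(f_2)}\sum_{\omega\bmod(f_1,f_2)}\overline\omega(-j_2/j_1)\,\omega(-n_1n_2')\overline\omega(n_1'n_2).
\]
Also $\psi(-X_1Z_2)\overline\psi(X_2Z_1)=\psi(c_1)\overline\psi(c_2)\psi(-n_1n_2')\overline\psi(n_1'n_2)$.

Now fix the signs of $n_1,n_1',n_2,n_2'$ and apply Mellin inversion to $\mathcal J_A$. The four sums become the $L$-functions in $\mathbf L$, with the Euler factors at primes dividing $f_1$ or $f_2$ removed. They are entire because $\psi\neq1$, so we may move the contours to $\operatorname{Re}s_j=\sigma$. There the removed Euler factors are $\prec1$, and the remaining powers have modulus
\[
\prod_{i=1,2}\Bigl(\frac{U^2f_i^2}{k_i^2c_i|D|}\Bigr)^{\sigma}\ll\frac{U^2f_1f_2}{(k_1k_2)^{2\sigma}|D|(c_1c_2)^{1/2}} .
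\]
We multiply this by $\phi(c)/\phi(f_1)\phi(f_2)$ and by the factor $T^{-1}$ from Lemma \ref{lem:arch}, and sum over $k_i$ and $f_i$. Since $U^2=Y^2|D|T$, the total is
\[
\prec Y^2\frac c{(c_1c_2)^{1/2}}=Y^2\Bigl(\frac c{(c_1,c_2)}\Bigr)^{1/2}.
\]
This proves (i). For generic $A$ of given determinant, the only factors above that depend on $A$ are $\tilde{\mathcal J}_A(\mathbf s)$ and $\overline\omega(t_A)$. Summing over $A$ before taking absolute values proves (ii).
\end{proof}

\subsection{Application of the large sieve}
We may restrict to a dyadic range $\Delta\leq|D|<2\Delta$, with $\Delta\leq L^2$, on which $T\asymp L^2/\Delta$. The density $\mu_T$ has mass $\O(T)$, and its marginal in each $\theta_j$ is $\O((1+|\theta_j|/T)^{-10})$. A primitive character of conductor $\asymp F$ induces a character modulo $D$ for $\O(\Delta/F)$ values of $D$. We use the inequality of arithmetic and geometric means, then \eqref{eq:sixth} and \eqref{eq:fourth}, and obtain
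\begin{align}
\sum_D\sum_{\psi\neq1}\sum_{\omega\,(D)}\int\mathbf L(\psi\omega,\theta)^{3/2}\mu_T(\theta)\,d\theta&\prec qL^2\Delta+(qL^2)^{3/2}\ll(qL^2)^{3/2},\label{eq:L6}\\
\sum_D\sum_{\omega\,(D)}\int\mathbf L(\psi\omega,\theta)\mu_T(\theta)\,d\theta&\prec qL^2\qquad\text{for each }\psi\neq1 .\label{eq:L4}
\end{align}

This is enough for $\mathcal O_1$. By the divisor bound, there are $\prec1$ matrices with given $D,\ell_1,\ell_2$. If $A$ is special, then one of the $\ell_i$ divides $D$. So \eqref{eq:alpha} gives
\[
\sum_{\det A=D}|\alpha_{\ell_1}\alpha_{\ell_2}|(D,\ell_1\ell_2)^{1/2}\prec L^2+L^{1/2}\cdot L\cdot L^{1/2}\ll L^2 .
\]
By Lemma \ref{lem:spectral}(i) and \eqref{eq:L4},
\[
\mathcal O_1\prec q^{-2}\cdot q^{1/2}\cdot Y^2L^2\cdot qL^2=Y^2L^4q^{-1/2}\leq Y^2L^3 .
\]

\subsection{Cancellation among matrices of one determinant}
For $\mathcal O_2$, Lemma \ref{lem:spectral}(ii) leads to the sums
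\[
\mathcal A(\psi,\omega):=\sum_{\substack{A\text{ generic}\\ \det A=D}}\varrho_AM_A(\psi)\overline\omega(t_A),\qquad\varrho_A:=\alpha_{\ell_1}\overline{\alpha_{\ell_2}}\gamma_A(\theta).
\]
All we use about the coefficients is that $\|\varrho\|_1\prec L^2$ and $\|\varrho\|_2^2\prec L^2$.

\begin{lemma}\label{lem:moments}
For each $D$ and $\theta$,
\[
\sum_{\psi\notin\mathcal E}\sum_{\omega\,(D)}|\mathcal A(\psi,\omega)|^2\prec qL^4,\qquad\sum_{\psi\notin\mathcal E}\sum_{\omega\,(D)}|\mathcal A(\psi,\omega)|^4\prec q^{1/2}L^8 .
\]
\end{lemma}

\begin{proof}
Given $D$, either of the fractions $t_A$, $t_A'$ determines $A$ up to $\O(1)$ choices. Distinct values of $t_A$ that are congruent modulo $D$ differ by $\gg|D|/L^2$. So each class modulo $D$ contains $t_A$ for $\O(T)$ matrices $A$. By orthogonality in $\omega$, the second moment is $\ll q|D|T\|\varrho\|_2^2\prec qL^4$.

In the same way, the fourth moment is at most
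\[
|D|\sum_{t_{A_1}t_{A_2}\equiv t_{A_3}t_{A_4}\,(D)}|\varrho_{A_1}\varrho_{A_2}\varrho_{A_3}\varrho_{A_4}|\,\Bigl|\sum_{\psi\notin\mathcal E}M_{A_1}M_{A_2}\overline{M_{A_3}M_{A_4}}(\psi)\Bigr| .
\]
By Lemma \ref{lem:mellin}, the inner sum is $\O(q^{1/2})$ unless
\begin{equation}\label{eq:resonance}
t_1t_2\equiv t_3t_4\bmod q\quad\text{for some }t_i\in\{t_{A_i},t'_{A_i}\}.
\end{equation}
By Young's inequality, the terms for which \eqref{eq:resonance} fails contribute
\[
\ll q^{1/2}|D|\,T\|\varrho\|_2^2\|\varrho\|_1^2\prec q^{1/2}L^8 .
\]

In the other terms the inner sum is $\O(q)$. Since $t_A\equiv t_A'\bmod D$, the congruence \eqref{eq:resonance} then holds modulo $qD$. For a positive rational $t$, let $\nu(t)$ be the sum of $|\varrho_A|$ over the $A$ with $t\in\{t_A,t_A'\}$. Then $\|\nu\|_2^2\prec L^2$. The multiplicative convolution $\nu*\nu$ is supported on fractions of size $\asymp1$ with denominator $\O(L^2)$. A class modulo $qD$ contains $\O(1+L^4/(q|D|))=\O(T)$ of these. So the terms in question contribute $\ll q|D|T\|\nu*\nu\|_2^2$.

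It remains to see that $\|\nu*\nu\|_2^2\prec\|\nu\|_2^4$; the contribution is then $\prec qL^6\leq q^{1/2}L^8$, by \eqref{eq:L-range}. Let $\nu'(m,n)^2$ be the sum of $\nu(t)^2$ over the reduced fractions $t$ with numerator divisible by $m$ and denominator divisible by $n$. By the divisor bound, $\sum\nu'(m,n)^2\prec\|\nu\|_2^2$. Two reduced fractions with reduced product $m/n$ have the form $gm_1/(hn_1)$ and $hm_2/(gn_2)$, where $m=m_1m_2$ and $n=n_1n_2$. Cauchy--Schwarz in $g,h$ gives
\[
\nu*\nu(m/n)\leq\sum_{m=m_1m_2,\ n=n_1n_2}\nu'(m_1,n_1)\nu'(m_2,n_2).
\]
Squaring, summing and using the divisor bound again finishes the proof.
\end{proof}

\subsection{H\"older's inequality}
By Lemma \ref{lem:spectral}(ii), each dyadic range and each orthant contributes to $\mathcal O_2$ an amount
\begin{equation}\label{eq:O2}
\prec\frac{Y^2}{q^2}\sum_D\int\sum_{\psi\notin\mathcal E}\sum_{\omega\,(D)}\mathbf L(\psi\omega,\theta)\,|\mathcal A(\psi,\omega)|\,\mu_T(\theta)\,d\theta .
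\end{equation}
Lemma \ref{lem:moments} and Cauchy--Schwarz give $\sum_{\psi,\omega}|\mathcal A|^3\prec q^{3/4}L^6$. The sum over $D$ and the integral have total mass $\O(\Delta T)=\O(L^2)$. By H\"older's inequality with exponents $3/2$ and $3$, together with \eqref{eq:L6}, the quantity \eqref{eq:O2} is
\[
\prec\frac{Y^2}{q^2}\cdot qL^2\cdot\bigl(q^{3/4}L^8\bigr)^{1/3}=Y^2q^{-3/4}L^{14/3}.
\]
Under the Lindel\"of hypothesis we bound $\mathbf L$ pointwise instead and use the second moment of $\mathcal A$. Then \eqref{eq:O2} is
\[
\prec\frac{Y^2}{q^2}\cdot L^2\,(q\Delta\cdot qL^4)^{1/2}\leq Y^2L^5/q\leq Y^2L^3 .
\]
This proves Proposition \ref{prop:O}, and with it Theorems \ref{thm:main} and \ref{thm:cond}.

\appendix
\section{Correlations of character sums over flags}\label{sec:sums}

All implied constants in this appendix are absolute. Sheaves have coefficients in $\overline\QQ_l\cong\mathbb C$, for a prime $l\neq q$. By Deligne's theorem we mean the result of \cite{De} that $H_c^i$ of a sheaf of weights $\leq w$ has weights $\leq w+i$, used together with the trace formula. Put
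\[
F(y):=\sum_{z\in\Fq}\chi(z)\chi(z-y)\bchi(z-1).
\]
By Weil's bound, $F(y)\ll q^{1/2}$ for all $y$. On $\Fq^\times$, the function $F$ is the multiplicative convolution of $\chi^2(z)\bchi(z-1)$ and $\chi(1-z)$. So for $y\neq0,1$, the number $-F(y)$ is the trace of Frobenius on a hypergeometric sheaf $\mathcal F$, with characters $1,\chi^2$ at $0$ and $\chi,\chi$ at $\infty$. These two lists are disjoint. By \cite[Thm.~8.4.2]{ESDE}, $\mathcal F$ is lisse and tame on $\PP^1-\{0,1,\infty\}$, geometrically irreducible of rank $2$, and pure of weight $1$. Its local monodromy at $1$ is unipotent, and at $\infty$ it is $\chi$ times a unipotent representation. Let $\mathcal F'$ be the corresponding sheaf for $\bchi$.

Let $\tau_1,\tau_2$ be triples over $\Fq$ whose matrix \eqref{eq:invariants} has nonzero entries. We use the notation \eqref{eq:XZ}, and put
\[
v_i:=\det(u_i,w_i,\cdot),\qquad H_1:=v_2u_1,\qquad H_2:=v_1u_2 .
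\]
Then $v_1w_2=Z_1$ and $v_2w_1=-Z_2$. No $v_i$ is proportional to a $\xi_j$, and no $u_i$ to a $w_j$. In particular, each equation $H_i=0$ defines the graph of a bijection between $\PP(\ker\xi_1)$ and $\PP(\ker\xi_2)$.

\begin{lemma}\label{lem:pointwise}
Let $k=\langle E_{\tau_1},E_{\tau_2}\rangle$.
\begin{enumerate}[(i)]
\item Suppose that $w_1,w_2$ are independent and that $\xi_1,\xi_2$ are independent. Then $k\ll q^{-1}$. If $X_1X_2Z_1Z_2H_1H_2\neq0$, then $k\ll q^{-3/2}$.
\item Suppose that $w_1,w_2$ are proportional and that $\xi_1,\xi_2$ are not. Then $k\ll q^{-1}$, and $k\ll q^{-2}$ if $X_1X_2\neq0$. The same holds with the roles of $w$ and $\xi$, and of $X$ and $Z$, exchanged.
\item If $(w_1,\xi_1)=(w_2,\xi_2)$ and $u_1,u_2$ are independent, then $k\ll q^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (iii), the stabilizer of $(w_1,\xi_1)$ in $\SL_3(\Fq)$ is doubly transitive on $\PP(\ker\xi_1)$. So $k$ does not depend on $u_1,u_2$, and \eqref{eq:relations} gives $k=-\|E_{\tau_1}\|^2/q$.

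In general, $q^3k$ is the sum over flags of $P(x)P'(\eta)$, where
\[
P(x)=\chi(v_1x\cdot\xi_2x)\bchi(\xi_1x\cdot v_2x),\qquad P'(\eta)=\chi(\eta w_1\cdot\eta u_2)\bchi(\eta u_1\cdot\eta w_2).
\]
Let $J$ and $J'$ be the sums of $P$ and $P'$ over $\PP^2(\Fq)$. Detecting $\eta x=0$ by additive characters, we get
\[
q^3k=\frac{JJ'}q+\frac1{q(q-1)}\sum_{x,\eta\in\Fq^3}P(x)P'(\eta)e(-\eta x/q).
\]
Expand the four factors of $P'$ in additive characters. The four Gauss sums have product $q^2$. The sum over $\eta$ then restricts $x$ to the nonzero multiples of $w_1+z_1u_1+r(w_2+z_2u_2)$, with $r\neq0$ and weight $\chi(z_1)\bchi(z_2)$. The outcome is
\begin{equation}\label{eq:flag-sum}
q^3k=\frac{JJ'}q+\sum_{r\neq0}F_1(r)\overline{F_2(r)},
\end{equation}
where
\begin{align*}
F_1(r)&=\sum_z\chi(z)\chi(b+\ell_2r+X_1z)\bchi(-Z_2+H_1z),\\
F_2(r)&=\sum_z\chi(z)\chi(a+\ell_1/r+X_2z)\bchi(Z_1+H_2z).
\end{align*}
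If $XZH\neq0$, a linear change of variable gives
\begin{equation}\label{eq:normal-form}
\sum_z\chi(z)\chi(B+Xz)\bchi(Z+Hz)=\chi\Bigl(-\frac{XZ}{H^2}\Bigr)F\Bigl(\frac{BH}{XZ}\Bigr).
\end{equation}

Consider (i), and suppose first that all six invariants are nonzero. Then the four linear forms in $P$ are in general position, and so are those in $P'$. Hence $J$ and $J'$ are Jacobi sums of modulus $q$. By \eqref{eq:normal-form}, the sum over $r$ has the same modulus as $\sum_rF(y_1)\overline{F(y_2)}$. Here $y_1$ is a nonconstant affine function of $r$, and $y_2$ is a nonconstant affine function of $1/r$ with nonzero constant term. At $r=\infty$, the sheaf $y_1^*\mathcal F\otimes y_2^*\mathcal F'$ has local monodromy $\chi$ times a unipotent representation. So its $H_c^2$ vanishes, and the sum is $\O(q^{3/2})$ by Deligne's theorem.

Now drop the assumption on the invariants. The form $\xi_1$ is not proportional to any other form in $P$, so Weil's bound on a pencil of lines gives $J\ll q^{3/2}$. Likewise $J'\ll q^{3/2}$. Weil's bound also gives $F_1(r)\ll q^{1/2}$ whenever $b+\ell_2r\neq0$, unless $X_1=Z_2=0\neq H_1$. The same holds for $F_2$, with the indices exchanged. Outside these two cases, \eqref{eq:flag-sum} is therefore $\O(q^2)$.

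The two cases are symmetric, so suppose that $X_1=Z_2=0\neq H_1$. Then $u_2$ lies in the span of $w_1,w_2$, while $u_1$ does not, and $u_1$ spans $\ker\xi_1\cap\ker\xi_2$. It follows that $X_2Z_1H_2\neq0$. The sum over $r$ then has modulus $(q-1)|\sum_r\chi(b+\ell_2r)\overline{F(y_2)}|$. This is $\O(q^2)$, because $\mathcal F'$ is geometrically irreducible of rank $2$. Part (i) follows.

In (ii), let $w_1,w_2$ be proportional, so that $Z_1=Z_2=0$. Then $F_i\ll1$ if $X_i\neq0$, and $F_i\ll q$ always. If $X_1=X_2=0$, then $u_1,u_2$ are proportional, so $H_1=0$ and $F_1=0$. The sum over $r$ is thus $\O(q^2)$, and it is $\O(q)$ when $X_1X_2\neq0$. If $H_2\neq0$, then $u_1,w_1,u_2$ is a basis and $J'=0$. If $H_2=0$, then $v_1,v_2$ are proportional, so $J\ll q$. In that case $J'\ll q$ as well, unless $u_1,u_2$ are proportional, which forces $X_1=X_2=0$. This proves the first half of (ii). The second half follows by duality: exchanging $x$ and $\eta$ carries $E_{(u,w,\xi)}$ to the complex conjugate of $E_{(v^{\mathsf T},\xi^{\mathsf T},w^{\mathsf T})}$, up to a factor of modulus one.
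\end{proof}

In the next lemma, $A$ and the $A_i$ are invertible matrices over $\Fq$ with nonzero entries, and $M_A$ is defined by \eqref{eq:M}.

\begin{lemma}\label{lem:mellin}
There is a set $\mathcal E$ of at most $13$ characters of $\Fq^\times$, containing the trivial one and depending only on $\chi$, with the following properties.
\begin{enumerate}[(i)]
\item We have $M_A(\psi)\ll q^{1/2}$ for all $\psi$, and $M_A(\psi)\ll1$ for $\psi\notin\mathcal E$.
\item If $t_1t_2\neq t_3t_4$ for all choices of $t_i\in\{t_{A_i},t'_{A_i}\}$, then
\[
\sum_{\psi\notin\mathcal E}M_{A_1}(\psi)M_{A_2}(\psi)\overline{M_{A_3}(\psi)M_{A_4}(\psi)}\ll q^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A formula for $K_A$.} Write $t=t_A$ and $t'=t_A'$; these are distinct. If $X_1X_2Z_1Z_2\neq0$ and $s=-X_1Z_2/(X_2Z_1)$, then a computation in the coordinates \eqref{eq:coordinates} gives
\[
H_1=X_2Z_1(\ell_2-as)/D,\qquad H_2=X_2Z_1(\ell_1s-b)/D .
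\]
Let $s\neq0,t,t'$. We use \eqref{eq:flag-sum} and \eqref{eq:normal-form}, and replace $r$ by $\ell_1r/a$. This gives
\begin{equation}\label{eq:K}
K_A(s)=q^{-3/2}\chi\Bigl(\frac{\ell_1^2\,s(s-t)^2}{a^2(s-t')^2}\Bigr)\sum_rF(y_1)\overline{F(y_2)}+\O(q^{-1/2}),
\end{equation}
where
\[
y_1=\frac{(t+t'r)(t'-s)}{(t'-t)s},\qquad y_2=\frac{(1+r)(s-t)}{r(t'-t)} .
\]
One of $y_1,y_2$ lies in $\{0,1,\infty\}$ exactly when $r$ is one of the five distinct points
\[
0,\quad\infty,\quad-1,\quad-t/t',\quad(s-t)/(t'-s).
\]
We omit these from the sum in \eqref{eq:K}; the change is absorbed by the error term. For $s\in\{t,t'\}$, Lemma \ref{lem:pointwise} gives $K_A(s)\ll q^{1/2}$.

\emph{The sheaf attached to $K_A$.} We use a standard consequence of Abhyankar's lemma \cite[\S4.7]{SE}. Let $S$ be a connected smooth $\ZZ_q$-scheme, and let $\mathcal G$ be lisse on the complement of finitely many disjoint sections of $\PP^1_S$. Then $\mathcal G$ is tame on every fibre, the characters of its local monodromy along a given section are the same on all geometric fibres, and its higher direct images with compact support are lisse on $S$.

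The Kummer sheaf of $\chi$ is defined over $\ZZ_q$. By the statement just quoted, $\mathcal F$ and $\mathcal F'$ therefore extend to lisse sheaves on $\PP^1-\{0,1,\infty\}$ over $\ZZ_q$. Apply it again to the sum over $r$. As in the proof of Lemma \ref{lem:pointwise}, $H_c^2$ vanishes, so $H^1_c$ is lisse of rank $4\cdot3=12$ on the $\ZZ_q$-scheme of pairwise distinct units $t,t',s$. Apply it a third time, to the projection $(t,t',s)\mapsto(t,t')$. We conclude that the main term in \eqref{eq:K} is, up to a constant of modulus one, the trace function of a sheaf $\mathcal K_A$ on $\Gm-\{t,t'\}$ that is lisse, tame, of rank $12$ and of weights $\leq0$. Moreover, the characters of $\mathcal K_A$ at $s=0$ do not depend on $A$. Let $\mathcal E$ consist of the trivial character and those characters of $\Fq^\times$ that occur among them. The bound $M_A\ll q^{1/2}$ now follows from the triangle inequality.

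Decompose the semisimplification of $\mathcal K_A$ over $\Fq$ into irreducible sheaves; each is pure. If one of them has a Kummer sheaf as a geometric constituent, then it is geometrically a sum of Kummer sheaves. It then extends to a lisse sheaf on $\Gm$, whose twist by $\overline\psi$ has no cohomology for $\psi\notin\mathcal E$. For such $\psi$ we may therefore write $M_A=M^{(1)}+M^{(2)}+M^{(3)}$, where the three terms are defined for all $\psi$ as follows.
\begin{itemize}
\item $M^{(1)}(\psi)=q^{-1/2}\sum_{s\neq0,t,t'}G_A(s)\overline\psi(s)$, where $G_A$ is the sum of the trace functions of the constituents with no Kummer part, times a constant of modulus one. By Deligne's theorem, $M^{(1)}\ll1$.
\item $M^{(2)}(\psi)=c\,\overline\psi(t)+c'\,\overline\psi(t')$, with $c,c'\ll1$ independent of $\psi$.
\item $M^{(3)}$ comes from the error term in \eqref{eq:K}. We have $M^{(3)}\ll1$, and $\sum_\psi|M^{(3)}(\psi)|^2\ll1$ by Parseval.
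\end{itemize}
This completes the proof of (i).

\emph{The correlation.} Insert these decompositions in the sum in (ii), and extend the sum to all $\psi$ at a cost of $\O(1)$. The terms that contain a factor $M^{(3)}$ are $\O(q^{1/2})$, by Cauchy--Schwarz. The terms that contain only factors $M^{(2)}$ vanish, by the hypothesis on the $t_i$. The conjugate of the trace function of a pure sheaf is the trace function of a twist of its dual. So a term with $n\geq1$ factors $M^{(1)}$ is bounded by $\O(1)$ expressions of the form
\begin{equation}\label{eq:convolution}
q^{1-n/2}\Bigl|\sum_{s_1\cdots s_n=z}G_1(s_1)\cdots G_n(s_n)\Bigr|,\qquad z\notin S_1\cdots S_n .
\end{equation}
Here each $S_i\subset\Fq^\times$ has two elements, and $G_i$ is the trace function of a sheaf $\mathcal G_i$ on $\Gm-S_i$, extended by zero. Each $\mathcal G_i$ is lisse and tame, of rank at most $12$ and of weights $\leq0$, with no geometric Kummer constituent. The condition on $z$ is again the hypothesis on the $t_i$.

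Up to sign, the sum in \eqref{eq:convolution} is the trace at $z$ of the convolution with compact supports $\mathcal C=\mathcal G_1[1]*_!\cdots*_!\mathcal G_n[1]$. Convolution with a perverse sheaf on $\Gm$ that has no Kummer subquotient preserves perversity (\cite[\S2.6]{RLS}, \cite[Ch.~2]{CE}). So $\mathcal C$ is perverse.

We claim that the cohomology sheaves of $\mathcal C$ are lisse outside $S_1\cdots S_n$. By induction, those of the convolution $\mathcal C'$ of the last $n-1$ factors are lisse outside $S'=S_2\cdots S_n$. The stalks of $\mathcal C'$ on $S'$ contribute translates of $\mathcal G_1$, which are lisse outside $S_1S'$. For $z\notin S_1S'$, the sets $\{0,\infty\}$, $S'$ and $z/S_1$ are disjoint. As $\mathcal G_1$ is tame, the Swan conductors of $\mathcal C'(s)\otimes\mathcal G_1(z/s)$ at these points do not depend on $z$. Deligne's semicontinuity theorem \cite{La} says that the cohomology of such a family of curves is lisse when the total Swan conductor is constant. This proves the claim.

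A perverse sheaf on a curve has cohomology only in degree $-1$ on any open set where it is lisse. So only $H_c^{n-1}$ contributes to the sum in \eqref{eq:convolution}. Its dimension is $\O(1)$, since Betti numbers remain bounded under convolution of sheaves of bounded conductor \cite[Thms.~6.8 and 7.3]{QST}. By Deligne's theorem the sum is $\O(q^{(n-1)/2})$. Hence \eqref{eq:convolution} is $\O(q^{1/2})$.
\end{proof}

\section{Comparison with earlier approaches}\label{sec:compare}
The remarks here are informal and are not used in the proofs.

\subsection{The family}
In \cite{HN} and \cite{Sh}, the coefficients of $\pi$ are transformed by Voronoi summation and then removed by Cauchy--Schwarz. Here they are removed by \eqref{eq:CS}. In spectral terms, that step places $\pi$ among the roughly $q^3$ forms of Iwahori level $q$ and bounded spectral parameter. The norm $\|\Theta\|^2$ is then an amplified fourth moment of twisted $L$-values over this family. Its diagonal alone gives $|L(\pi\otimes\chi,\frac12)|^4\prec q^3/L$. On this scale, Sharma's bound corresponds to $L=q^{1/8}$ and ours to $L=q^{9/20}$.

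\subsection{The distance to $5/8$}
The sum $\mathcal A$ has about $L^2$ terms, and its typical size is $L$. If the four $L$-functions in \eqref{eq:O2} were bounded, this would allow $L=q^{1/2}$, as in Theorem \ref{thm:cond}. Unconditionally, we must allow for their being large exactly where $\mathcal A$ is large. The large sieve loses a factor $q$ on the eighth moment over the moduli $qD$, and much less on the sixth. This is why we need the third moment of $\mathcal A$. Estimating it by the second moment and the trivial bound would give $\delta<1/10$. Lemma \ref{lem:mellin}(ii) raises this to $9/80$. Square-root cancellation in the third moment of $\mathcal A$, for $L$ near $q^{1/2}$, would give $\delta<1/8$ without any hypothesis. We do not know how to prove it.

\end{document}
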